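# Sp₂ₙ(ℤ) is invariably generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group is *invariably generated* if no proper subgroup meets every conjugacy class. Kantor, Lubotzky and Shalev asked whether every invariably generated linear group is virtually solvable, and which arithmetic groups are invariably generated. We prove that $G(R)$ is invariably generated for every simply connected Chevalley group $G$ with two root lengths and every subring $R$ of $\mathbb Q$. This includes $\mathrm{Sp}_{2n}(\mathbb Z)$ and $\mathrm{Sp}_{2n}(\mathbb Q)$ for $n\ge2$. For large $n$, the group $\mathrm{Sp}_{2n}(\mathbb Z)$ even has two conjugacy classes such that every pair of representatives generates a subgroup of finite index. We also determine the fields $k$ of characteristic zero for which $G_2(k)$ is invariably generated.

## 1. Introduction

### Previous results

Dolfi, Guralnick, Herzog and Praeger [DGHP] studied what a subgroup is forced to contain if it meets prescribed conjugacy classes. They showed that every nonsolvable finite group, and every nonsolvable finitely generated linear group, has two classes such that any pair of representatives generates a nonsolvable subgroup. In a finite simple group, two classes can be chosen so that every pair generates the whole group [GMa, KLS1]. The conjecture in [DGHP] that classes of elements of prime order suffice for almost all groups of Lie type was recently disproved in [GSW].

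For infinite linear groups, a more basic question has remained open: can conjugacy classes force generation at all? A group is *invariably generated* (IG) if no proper subgroup meets all its conjugacy classes. Equivalently, every transitive action on more than one point has a fixed-point-free element. The group is FIG if finitely many classes suffice. The following was known.

- Finite groups are IG (Jordan). The class of IG groups is closed under extensions, so virtually solvable groups are IG (Wiegold; see [KLS2, Corollary 2.3]).
- A linear group is FIG if and only if it is finitely generated and virtually solvable [KLS2, Theorem 1.1].
- Lattices in simple Lie groups of rank one are not IG [Ge]. Neither are certain arithmetic groups with the congruence subgroup property [GMe].
- Finitely generated groups that are IG but not FIG were constructed in [Mi, GL]. Cox and Thillaisundaram [CT] asked for more natural examples.

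Kantor, Lubotzky and Shalev asked whether every IG linear group is virtually solvable [KLS2, Problem 8], and whether arithmetic groups can be IG [KLS2, §1]. In positive characteristic, locally finite groups give easy counterexamples to the first question. To my knowledge, no counterexample was known that is finitely generated or of characteristic zero.

### New results

**Theorem A.** *Let $G$ be a simply connected Chevalley group of type $B_n$ or $C_n$ ($n\ge2$), $F_4$ or $G_2$. Then $G(R)$ is invariably generated for every subring $R$ of $\mathbb Q$.*

In particular, Problem 8 of [KLS2] has a negative answer. The group $\mathrm{Sp}_4(\mathbb Z)$ is finitely presented, linear and IG, but it is neither virtually solvable nor FIG.

Theorem A rests on an arithmeticity criterion. Let $\mathfrak g$ be an absolutely simple Lie algebra over a field $k$ of characteristic zero, and put $\bar{\mathfrak g}=\mathfrak g\otimes\bar k$ and $G^{\rm ad}=\mathrm{Aut}(\bar{\mathfrak g})^\circ$.

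- A *long root element* is a $G^{\rm ad}$-conjugate of a nonzero vector in a long root space. If there is only one root length, all roots count as long.
- An automorphism $s\neq1$ is *small* if $x$ and $sx$ are orthogonal under the Killing form for every long root element $x\in\bar{\mathfrak g}$.
- A subgroup $H\le\mathrm{Aut}(\mathfrak g)$ is called *Zariski dense* if $H\cap G^{\rm ad}$ is dense in $G^{\rm ad}$.

**Theorem B.** *Let $\mathfrak g$ be an absolutely simple Lie algebra over $\mathbb Q$ of real rank at least $2$, and let $\Gamma$ be an arithmetic subgroup of $\mathrm{Aut}(\mathfrak g)$.*

1. *Let $H\le \mathrm{Aut}(\mathfrak g)$ be Zariski dense. Suppose $H$ contains a small automorphism, and contains $\exp(\operatorname{ad}x)$ for some long root element $x\in\mathfrak g$. Then $H\cap\Gamma$ has finite index in $\Gamma$.*
2. *If $\mathfrak g$ contains a long root element and $\Gamma$ contains a small automorphism, then $\Gamma$ is IG.*

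By Lemma 3.1 and closure under extensions, the following groups are therefore IG:

- every finite-index subgroup of $\mathrm{Sp}_{2n}(\mathbb Z)$, $n\ge2$, that contains a noncentral involution;
- the orthogonal group of a nondegenerate integral lattice of rank at least $5$ and rational Witt index at least $2$, provided it contains a reflection (for example, that of the K3 lattice);
- $\mathrm{SL}_{2m}(\mathbb Z)\rtimes\langle\tau\rangle$ for $m\ge2$, where $\tau$ is the inverse transpose.

No finite set of classes forces generation of these groups. But very few classes force generation up to finite index, which gives an arithmetic counterpart of the two-class theorems above.

**Theorem C.** *Let $G$ be as in Theorem A. There are four conjugacy classes of $G(\mathbb Z)$ such that every subgroup meeting all of them has finite index. For $\mathrm{Sp}_{2n}(\mathbb Z)$ three classes suffice, and two suffice if $n=4$ or $n$ is sufficiently large.*

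In type $G_2$ we are not restricted to $\mathbb Q$.

**Theorem D.** *Let $G$ be the Chevalley group of type $G_2$.*

1. *For a field $k$ of characteristic zero, $G(k)$ is IG if and only if $k$ has a field extension of degree $2$ or $3$.*
2. *$G(\mathcal O_S)$ is IG for every ring $\mathcal O_S$ of $S$-integers in a number field, with $S$ finite.*

Thus the split Lie groups $G_2(\mathbb R)$ and $G_2(\mathbb Q_p)$ are IG as abstract groups. This also refutes the conjecture in [GN] that real semisimple groups of higher rank are never topologically invariably generated.

### Method and scope

Here is the proof for $\mathrm{Sp}_{2n}(\mathbb Z)$. A subgroup meeting every class is Zariski dense. It contains a transvection, in some direction $v$, and a noncentral involution $s$. By density we may assume that $v$ is not an eigenvector of $s$. Since
$$\omega(v,sv)=\omega(sv,v)=-\omega(v,sv),$$
the subgroup contains transvections in two independent orthogonal directions. It then has finite index by the criterion of Singh and Venkataramana [SV], in the form given in [BDN]. Jordan's theorem finishes the proof.

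The proofs below do not use that criterion. Lemma 4.2 extends its underlying idea to all Lie types, using the calculus of extremal elements [CSUW]. Small elements come from work of Tomanov [To] and Gordeev [Go] on identities with constants. Stepanov [St] used such identities to describe overgroups of elementary subgroups.

The method does not decide whether $\mathrm{SL}_n(\mathbb Z)$ ($n\ge3$) or $\mathrm{SL}_n(\mathbb Q)$ is IG. These are Problems 6 and 7 of [KLS2], and they remain open.

## 2. Quoted results

Besides the standard theory of algebraic and arithmetic groups, we use the following results.

**(J)** (Jordan) A subgroup of finite index that meets every conjugacy class is the whole group.

**(M)** (Mal'cev; see [Ra1, Chapter II]) Let $U$ be a unipotent $\mathbb Q$-group, and let $X$ be a set of rational elements generating its Lie algebra. Then every element of $U(\mathbb Q)$ has a positive power in $\langle\exp X\rangle$.

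**(BM)** (Benoist–Miquel [BM], building on work of Raghunathan, Venkataramana and Oh) In a simple real algebraic group of real rank at least $2$, a discrete Zariski dense subgroup that contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice.

In the remaining statements, $G$ is a simply connected almost simple Chevalley group of rank at least $2$. We use Steinberg's notation $x_\alpha(t)$, $w_\alpha(t)$, $h_\alpha(t)$.

**(PR)** (Prasad–Rapinchuk [PR]) Some $\gamma\in G(\mathbb Z)$ generates a Zariski dense subgroup of a maximal $\mathbb Q$-torus $T$ for which the image of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ in $\mathrm{Aut}\,X^*(T)$ contains the Weyl group.

**(CSP)** (Bass–Milnor–Serre, Matsumoto [Ma]) Every finite-index subgroup of $G(\mathbb Z)$ contains a principal congruence subgroup.

**(TP)** (Tits; see [Pr]) Every proper open subgroup of $G(\mathbb Q_p)$ is bounded.

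**(T)** (Tits [Ti]; see also [Ra2]) If $\mathfrak a$ is a nonzero ideal of a ring of $S$-integers $\mathcal O_S$, then the groups $x_\alpha(\mathfrak a)$, for all roots $\alpha$, generate a subgroup of finite index in $G(\mathcal O_S)$.

## 3. Long root elements and small automorphisms

Let $\mathfrak g$ be absolutely simple of absolute rank at least $2$, over a field $k$ of characteristic zero. Let $(\,,\,)$ be the multiple of the Killing form for which long roots have squared length $2$.

The set $\mathcal C$ of long root elements of $\bar{\mathfrak g}$ is a single $G^{\rm ad}$-orbit. It is an irreducible cone that spans $\bar{\mathfrak g}$ and is preserved by all automorphisms. For $x\in\mathcal C$ and $w\in\bar{\mathfrak g}$,
$$(x,x)=0,\qquad [x,[x,w]]=-2(x,w)\,x. \tag{1}$$

Let $x\in\mathcal C\cap\mathfrak g$, and choose an $\mathfrak{sl}_2$-triple $(x,h,f)$ in $\mathfrak g$. The eigenspaces of $\operatorname{ad}h$ give the usual grading
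$$\mathfrak g=\mathfrak g_{-2}\oplus\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1\oplus\mathfrak g_2,\qquad \mathfrak g_2=kx.$$
The stabilizer $P_x\le G^{\rm ad}$ of the line through $x$ is parabolic. Its unipotent radical $U_x$ has Lie algebra $\mathfrak u_x=\mathfrak g_1\oplus\mathfrak g_2$, a Heisenberg algebra with centre $kx$. Since $x^\perp=\mathfrak g_{\ge-1}$,
$$[x,x^\perp]\subseteq\mathfrak u_x. \tag{2}$$

Also $[x,\mathfrak g_{-1}]=\mathfrak g_1$. The algebra $\mathfrak g_0$ acts faithfully on $\mathfrak g_1$, because $\mathfrak g_1$ and its dual $\mathfrak g_{-1}$ generate $\mathfrak g$.

The $\bar{\mathfrak g}_0$-module $\bar{\mathfrak g}_1$ is irreducible except in type $A$. In type $A$ it is the sum of two nonisomorphic irreducible modules, and each of them spans, together with $x$, the nilradical of a maximal parabolic subalgebra. Hence, in all types:

$(*)$ *A $P_x$-submodule of $\bar{\mathfrak u}_x$ properly containing $\bar kx$ is the nilradical of a proper parabolic subalgebra. Outside type $A$ it equals $\bar{\mathfrak u}_x$.*

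**Lemma 3.1.** *The following automorphisms are small:*

- *(a) conjugation on $\mathfrak{sp}(V)$ by a noncentral involution of $\mathrm{Sp}(V)$;*
- *(b) conjugation on $\mathfrak{so}(V)$, $\dim V\ge5$, by a reflection;*
- *(c) $X\mapsto-JX^{T}J^{-1}$ on $\mathfrak{sl}_{2m}$, $m\ge2$, where $J$ is invertible and alternating;*
- *(d) in type $F_4$, the element $h_\alpha(-1)$ with $\alpha$ short;*
- *(e) in type $G_2$, an element of order $3$ in the $\mathrm{SL}_2$ of a short root.*

*Moreover, for every $G$ in Theorem A, some element of $G(\mathbb Z)$ acts as a small automorphism.*

*Proof.* In each case the automorphism $s$ is clearly nontrivial.

(a) The long root elements are the maps $x_v:u\mapsto\omega(u,v)v$, and $\operatorname{tr}(x_vx_w)=-\omega(v,w)^2$. We saw in §1 that $\omega(v,sv)=0$.

(b) Identify $\mathfrak{so}(V)$ with $\Lambda^2V$. The long root elements are the $a\wedge b$ with $a,b$ spanning a totally isotropic plane. This plane meets the reflecting hyperplane, so we may assume $sa=a$. Then $a$ is orthogonal to both $sa$ and $sb$, so $a\wedge b$ is orthogonal to $sa\wedge sb$.

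(c) A long root element has the form $x=vw^T$, and $\operatorname{tr}(x\cdot sx)=-(w^TJw)(v^TJ^{-1}v)=0$.

(d), (e) Let $\mathfrak m\subset\bar{\mathfrak g}$ be the fixed algebra of $s$, and put $\mathfrak p=\mathfrak m^\perp$. In (d), $\mathfrak m$ has type $B_4$ and $\mathfrak p$ is the spin module. In (e), $s$ is conjugate over $\bar k$ to $h_\alpha(\zeta_3)$ with $\alpha$ short. So $\mathfrak m$ is the long root subalgebra $\mathfrak{sl}_3$, and $\mathfrak p$ is the sum of the natural module and its dual.

Let $(m_i)$ and $(m^i)$ be dual bases of $\mathfrak m$. The Casimir operator $\Omega=\sum_i\operatorname{ad}m_i\operatorname{ad}m^i$ acts by $(\lambda,\lambda+2\rho)$ on a module of highest weight $\lambda$. It therefore acts on $\mathfrak m$ and $\mathfrak p$ by scalars $c_{\mathfrak m},c_{\mathfrak p}$. These are $14,9$ in (d) and $6,8/3$ in (e).

Write $x\in\mathcal C$ as $x_{\mathfrak m}+x_{\mathfrak p}$, and put $q=(x_{\mathfrak m},x_{\mathfrak m})=-(x_{\mathfrak p},x_{\mathfrak p})$. By invariance of the form and (1),
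$$(c_{\mathfrak m}-c_{\mathfrak p})q=(x,\Omega x)=\sum_i([x,[x,m_i]],m^i)=-2q.$$
Hence $q=0$. Since $s+s^{-1}$ is scalar on each of $\mathfrak m$ and $\mathfrak p$, we get $2(x,sx)=(x,(s+s^{-1})x)=0$.

The last assertion is now clear in types $C_n$, $F_4$ and $G_2$. In type $B_n$ take
$$\prod_{1\le i\le n/2}h_{\varepsilon_{2i-1}+\varepsilon_{2i}}(-1),$$
multiplied by $w_{\varepsilon_n}(1)$ if $n$ is odd. On the natural module this element has eigenvalue $-1$ with multiplicity $2n$ and eigenvalue $1$ once. It acts as minus a reflection, so (b) applies. ∎

Now fix a small automorphism $s$ and $x\in\mathcal C\cap\mathfrak g$. For $g\in G^{\rm ad}$ put
$$y_g=gsg^{-1}x\in\mathcal C.$$
Smallness gives $(x,y_g)=0$. Define a subspace $\mathfrak v\subseteq\bar{\mathfrak g}$ as follows.

- *Case 1: some $[x,y_g]$ is nonzero.* Let $\mathfrak v$ be spanned by $x$ and all $[x,y_g]$.
- *Case 2: every $[x,y_g]$ is zero.* Let $\mathfrak v$ be spanned by $x$ and all $[x,[y_g,w]]$ with $w\in\bar{\mathfrak g}$.

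The span is unchanged if $g$ is restricted to a Zariski dense subset of $G^{\rm ad}$ and $w$ is restricted to $\mathfrak g$.

**Lemma 3.2.** *The space $\mathfrak v$ lies in $\bar{\mathfrak u}_x$ and is the nilradical of a proper parabolic subalgebra. Outside type $A$ it equals $\bar{\mathfrak u}_x$.*

*Proof.* The inclusion follows from (2), since in Case 2 we have $(x,[y_g,w])=([x,y_g],w)=0$. For $p\in P_x$, the vector $py_g$ is proportional to $y_{pg}$, so $\mathfrak v$ is $P_x$-invariant. By $(*)$ it suffices to show that $\mathfrak v\ne\bar kx$.

In Case 1, a nonzero $[x,y_g]$ cannot be a multiple of $x$, because $\operatorname{ad}y_g$ is nilpotent.

In Case 2, suppose $\mathfrak v=\bar kx$, and let $y=y_g$. Since $y$ commutes with $x$, we have $y=y_0+y_1+y_2$ with $y_i\in\bar{\mathfrak g}_i$. Moreover $[y,[x,w]]=[x,[y,w]]\in\bar kx$ for all $w$. Taking $w\in\bar{\mathfrak g}_{-1}$ gives $[y_0,\bar{\mathfrak g}_1]=0$, so $y_0=0$. Taking $w=f$ gives $y_1=0$.

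Thus $y_g\in\bar kx$ for all $g$, so every element of $\mathcal C$ is an eigenvector of $s$. As $\mathcal C$ is irreducible and spans $\bar{\mathfrak g}$, the automorphism $s$ is scalar. Hence $s=1$, a contradiction. ∎

## 4. Proof of Theorem B

Let $k=\mathbb Q$, and let $H\le\mathrm{Aut}(\mathfrak g)$ be Zariski dense. Put
$$N=\{a\in\mathfrak g\text{ nilpotent}:\ \exp(m\operatorname{ad}a)\in H\text{ for some integer }m\ge1\}.$$
This set is invariant under $H$ and under rational scalars.

**Lemma 4.1.** *A solvable subalgebra of $\mathfrak g$ generated by elements of $N$ is contained in $N$.*

*Proof.* By Lie's theorem, its image under $\operatorname{ad}$ is triangular in some basis of $\bar{\mathfrak g}$. The generators are strictly triangular, so the whole subalgebra is. It is therefore the Lie algebra of a unipotent $\mathbb Q$-group. Apply (M) to suitable integer multiples of the generators. ∎

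In particular, $N\cap\mathfrak u_x$ is a $\mathbb Q$-subspace for each $x\in\mathcal C\cap\mathfrak g$.

**Lemma 4.2.** *Let $x,y\in N\cap\mathcal C$ with $(x,y)=0$. Then $[x,y]\in N$. If $[x,y]=0$, then $[x,[y,w]]\in N$ for all $w\in\mathfrak g$.*

*Proof.* By (1), $[x,y]$ commutes with $x$ and $y$. The first claim follows from Lemma 4.1.

Suppose $[x,y]=0$. All the elements $[x,[y,w]]$ lie in $\mathfrak u_x$ by (2), so it suffices to treat $w$ in a spanning set of $\mathfrak g$. The elements $z\in Hx$ with $(x,z)(y,z)\ne0$ form such a set, because they are Zariski dense in $\mathcal C$.

Fix such a $z$, and note that $z\in N$. After multiplying $y$ by a nonzero rational number, we may assume $(x,z)=(y,z)=t$. This is the step that requires the ground field to be $\mathbb Q$. Put
$$a=y-x,\qquad b=[z,a],\qquad c=[a,b].$$
Then $a\in N$ by Lemma 4.1. Since $(z,a)=0$, identity (1) gives $[z,b]=0$. It also gives
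$$c=-[a,[a,z]]=2t(x+y)+2[x,[y,z]]. \tag{3}$$

We claim that $c$ commutes with $x$, $y$ and $z$. Indeed,
$$[x,c]=-4(x,[y,z])x=-4([x,y],z)x=0.$$
Likewise $[y,c]=0$, since $[x,[y,z]]=[y,[x,z]]$. Finally,
$$[z,c]=[b,b]+[a,[z,b]]=0.$$
So $c$ commutes with $a$ and $b$, and $a,b,c$ span a solvable subalgebra.

Choose $m\ge1$ with $\exp(m\operatorname{ad}z)\in H$. Then $a+mb=\exp(m\operatorname{ad}z)\,a$ lies in $N$. The elements $a$ and $a+mb$ generate the subalgebra just described, so $c\in N$. Lemma 4.1, applied to the commuting elements $x,y,c$, together with (3), now gives $[x,[y,z]]\in N$. ∎

*Proof of Theorem B(1).* Let $s\in H$ be small and let $x\in N\cap\mathcal C$. For $g\in H\cap G^{\rm ad}$ we have $y_g\in N\cap\mathcal C$. By Lemma 4.2, the space $\mathfrak v$ of Lemma 3.2 is spanned by elements of $N\cap\mathfrak u_x$. So $\mathfrak v$ is defined over $\mathbb Q$, and its rational points lie in $N$.

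Let $U=\exp(\operatorname{ad}\mathfrak v)$. It is the unipotent radical of a proper parabolic $\mathbb Q$-subgroup. Put $\Delta=H\cap\Gamma\cap G^{\rm ad}$, a discrete subgroup of $G^{\rm ad}(\mathbb R)$.

Every rational unipotent element has a positive power in $\Gamma$. Hence $\exp(\operatorname{ad}a)$ has a positive power in $\Delta$ for every $a\in N$. This has two consequences.

- The discrete group $\Delta\cap U$ is Zariski dense in $U$, so it is a lattice in $U(\mathbb R)$.
- The Lie algebra of the Zariski closure of $\Delta$ contains $Hx$, which spans $\mathfrak g$. So $\Delta$ is Zariski dense.

By (BM), $\Delta$ is a lattice in $G^{\rm ad}(\mathbb R)$. It therefore has finite index in $\Gamma$. ∎

*Proof of Theorem B(2).* Let $H\le\Gamma$ meet every conjugacy class, and choose a $\Gamma$-invariant lattice $\Lambda\subset\mathfrak g$. By (J), $H$ and $\Gamma$ have the same image in $\mathrm{GL}(\Lambda/2^m\Lambda)$ for every $m$. Thus $H$ is $2$-adically dense in $\Gamma$, and the two groups have the same Zariski closure. By Borel's density theorem, $H$ is Zariski dense.

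The group $\Gamma$ contains a small automorphism and an element $\exp(\operatorname{ad}x)$ with $x\in\mathcal C\cap\mathfrak g$. Both properties are invariant under conjugation, so $H$ contains such elements too. By part (1), $H$ has finite index, and (J) gives $H=\Gamma$. ∎

## 5. Proofs of Theorems A and C

Let $G$ be as in Theorem A. Choose four elements of $G(\mathbb Z)$:

- $u=x_\beta(1)$ with $\beta$ long;
- an element $s$ acting as a small automorphism (Lemma 3.1);
- the regular unipotent element $r=\prod_{\alpha\text{ simple}}x_\alpha(1)$;
- an element $\gamma$ as in (PR).

**Proposition 5.1.** *If $H\le G(\mathbb Q)$ contains $G(\mathbb Q)$-conjugates of $u,s,r,\gamma$, then $H$ contains a finite-index subgroup of $G(\mathbb Z)$.*

*Proof.* The map $G\to G^{\rm ad}$ has finite kernel and sends $G(\mathbb Z)$ to an arithmetic group. By Theorem B(1), it suffices to prove that the Zariski closure $M$ of $H$ is $G$. For this we may assume $\gamma\in H$.

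Then $M$ is a $\mathbb Q$-group containing $T$. Its Lie algebra is the sum of $\operatorname{Lie}T$ and the root spaces for a Galois-invariant set $\Psi$ of roots. By (PR), $\Psi$ is invariant under the Weyl group, which is transitive on the roots of each length.

The set $\Psi$ is nonempty, because $\operatorname{Lie}M$ contains a regular nilpotent element. If $\Psi$ contains the short roots, then it contains all roots, since some long root is a sum of two short ones. So if $M\ne G$, then $\Psi$ is the set of long roots.

The long roots span a proper sublattice of the root lattice. Hence some nontrivial semisimple element of $G^{\rm ad}$ centralizes $\operatorname{Lie}M$. This is impossible, because the centralizer in $G^{\rm ad}$ of a regular nilpotent element is unipotent. ∎

*Proof of Theorem A.* Write $R=\mathbb Z[1/p:p\in S]$, where $S$ is a possibly infinite set of primes. Let $H\le G(R)$ meet every conjugacy class. By Proposition 5.1 and (CSP), $H$ contains a principal congruence subgroup of $G(\mathbb Z)$.

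Embed $G(\mathbb Q)$ in the finite adelic group $G(\mathbb A_f)$, and let $\bar H$ be the closure of $H$. The group $H$ is open, hence closed, in $G(\mathbb Q)$, so $H=\bar H\cap G(\mathbb Q)$. By strong approximation, $\bar H$ is open in $G(\mathbb A_f)$.

Let $p\in S$. The projection of $\bar H$ to $G(\mathbb Q_p)$ is open. It is unbounded, because $H$ contains a conjugate of $h_\alpha(p)$. By (TP) it equals $G(\mathbb Q_p)$. Consequently, the intersection of $\bar H$ with the factor $G(\mathbb Q_p)$ is open and normal in that factor, and so is the whole factor.

Since $\bar H$ is closed, it contains the restricted product $G_S$ of the groups $G(\mathbb Q_p)$, $p\in S$. Put
$$K=G_S\times\prod_{p\notin S}G(\mathbb Z_p).$$
The quotient $K/G_S$ is compact and $\bar H$ is open, so $[K:\bar H]<\infty$. As $G(R)\le K$, it follows that $[G(R):H]<\infty$. By (J), $H=G(R)$. ∎

For Theorem C we use a well-known lemma.

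**Lemma 5.2.** *Let $V=\mathbb Q^{2n}$, and let $H\le\mathrm{Sp}(V)$ be irreducible over $\mathbb Q$ and contain a transvection. Then either $H$ is Zariski dense, or $H$ transitively permutes the summands of an orthogonal decomposition $V=V_1\perp\dots\perp V_d$ with $2\le d\le n$.*

*Proof.* Let $v$ be the direction of the transvection. Join two vectors of $Hv$ if they are not orthogonal, and let the $V_i$ be the spans of the connected components of this graph. They are mutually orthogonal and are permuted transitively by $H$. By irreducibility they span $V$. Hence their sum is direct and each is nondegenerate.

Suppose there is only one component. Identify $\mathfrak{sp}(V)$ with $\mathrm{Sym}^2V$ so that
$$[ab,w^2]=2\bigl(\omega(a,w)b+\omega(b,w)a\bigr)w.$$
The Lie algebra $\mathfrak h$ of the Zariski closure of $H$ contains $w^2$ for all $w\in Hv$. Suppose $\mathrm{Sym}^2W\subseteq\mathfrak h$ and $w\in Hv$ is not orthogonal to $W$. The formula gives $Ww\subseteq\mathfrak h$, so $\mathrm{Sym}^2(W+\mathbb Qw)\subseteq\mathfrak h$. By connectedness and induction, $\mathfrak h=\mathfrak{sp}(V)$. ∎

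*Proof of Theorem C.* The statement about four classes follows from Proposition 5.1. Now let $G=\mathrm{Sp}_{2n}$. By Theorem B(1), it suffices to find classes that force Zariski density, a transvection and a noncentral involution.

*Three classes.* Use $u,s,\gamma$. Every nonzero power of $\gamma$ generates a dense subgroup of $T$, and the Galois group is transitive on the weights of $T$ on $V$. So every such power is irreducible over $\mathbb Q$. Lemma 5.2 gives density.

*Two classes.* For an odd prime $p$, let $A_p\in\mathrm{Sp}_{p-1}(\mathbb Z)$ have the cyclotomic polynomial $\Phi_p$ as its characteristic polynomial. For example, take the action of $X\mapsto\zeta_pX$ on the first homology of the compact Riemann surface $Y^2=X^p-1$.

Suppose we have odd primes $p_1,\dots,p_a$ and $q_1,\dots,q_b$, with $b\ge2$ and repetitions allowed, such that:

1. $2+\sum(p_i-1)=2n=\sum(q_j-1)$;
2. $p_1-1>n$;
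3. no nonempty proper subsum of the $q_j-1$ equals a possibly empty subsum of the $p_i-1$ plus $0$, $1$ or $2$.

Put
$$\xi=\begin{pmatrix}1&1\\0&1\end{pmatrix}\oplus A_{p_1}\oplus\dots\oplus A_{p_a},\qquad \eta=(-A_{q_1})\oplus A_{q_2}\oplus\dots\oplus A_{q_b}.$$
A power of $\xi$ is a transvection, and a power of $\eta$ is a noncentral involution. Let $H$ contain conjugates of $\xi$ and $\eta$.

By condition 3, these conjugates have no nonzero proper invariant rational subspaces of equal dimension. So $H$ is irreducible. If $H$ permuted a decomposition as in Lemma 5.2, a conjugate of $\xi^{n!}$ would preserve each $V_i$. But $\dim V_i\le n$, while the characteristic polynomial of $\xi^{n!}$ has the irreducible factor $\Phi_{p_1}$ of degree greater than $n$. Hence $H$ is Zariski dense.

It remains to find the primes. For $n=4$, take $p_1=7$ and $q_1=q_2=5$.

For large $n$, we use the theorem that every large odd integer $m$ is a sum of three primes of size $m/3+o(m)$ (Haselgrove; see [MMS]). Choose a prime $p_1=(6/5+o(1))n$, and apply the theorem to write
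$$2n+2-p_1=p_2+p_3+p_4,\qquad 2n+3=q_1+q_2+q_3.$$
In units of $n/15$ and up to $o(1)$, the subsums of the $p_i-1$ are $0,4,8,12,18,22,26,30$. The nonempty proper subsums of the $q_j-1$ are $10$ and $20$. So all three conditions hold for large $n$. ∎

## 6. Proof of Theorem D

In this section $G=G^{\rm ad}$ has type $G_2$, with short simple root $\alpha$ and long simple root $\beta$. We write $\exp a$ for $\exp(\operatorname{ad}a)$.

**Proposition 6.1.** *Let $D$ be an integral domain of characteristic zero with fraction field $k$. Let $H\le G(D)$ be Zariski dense and meet every conjugacy class of $G(D)$. Then there are a nonzero ideal $\mathfrak a$ of $D$ and a $G(k)$-conjugate of $H$ that contains $x_\delta(\mathfrak a)$ for all roots $\delta$.*

*Proof.* The group $H$ contains $\exp x$ for some $x\in\mathcal C\cap\mathfrak g$. It also contains a conjugate $s$ of the element in Lemma 3.1(e). We use the elements $y_g$ of §3. Note that $\exp y_g\in H$ for $g\in H$.

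*Step 1: Case 1 of §3 holds.* In the grading defined by the highest root, $\mathfrak g_1$ is the symmetric cube of the natural module for the $\mathrm{SL}_2$ of $\alpha$. Nonzero cubes $v^3$ are long root elements, and $[v^3,w^3]\ne0$ when $v,w$ are independent. An element of order $3$ in $\mathrm{SL}_2$ is not scalar, so $[y,sy]\ne0$ for some $y\in\mathcal C$. Equivalently, some $[x,y_g]$ is nonzero.

By Lemma 3.2, $x$ and the elements $[x,y_g]$ with $g\in H$ span $\mathfrak u_x$.

*Step 2: a ring of root parameters.* Fix $z=y_{g_0}$ with $g_0\in H$ and $[x,z]\notin kx$. Define $F\in k[G]$ by $F(g)=(x,[y_g,z])$. Applying $(\operatorname{ad}x)^2$ to $[y_g,z]$ and using (1) gives
$$[[x,y_g],[x,z]]=-F(g)\,x. \tag{4}$$
Since $[x,z]$ is not central in $\mathfrak u_x$, the function $F$ is nonzero. On the other hand, $s$ fixes a long root element, so $y_g=x$ for some $g\in G(\bar k)$, and then $F(g)=0$. Thus $F$ is nonconstant.

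If $a,b$ are nilpotent and commute with $[a,b]$, then the group commutator of $\exp a$ and $\exp b$ is $\exp[a,b]$. Let
$$B=\{t\in k:\exp(tx)\in H\},$$
an additive group containing $1$. For $t\in B$ and $g\in H$, we obtain
$$\exp(t[x,y_g])\in H. \tag{5}$$
In particular $\exp[x,z]\in H$. A second commutator and (4) give $tF(g)\in B$. Hence $B$ contains the ring $R_0=\mathbb Z[F(H)]$.

*Step 3: this ring is large.* Let $W\subset k[G]$ be the finite-dimensional module spanned by the right translates of $F$. Denote the representation by $\pi$ and its character by $\chi$.

By density, choose $h_1,\dots,h_d\in H$ such that the functions $F(\,\cdot\,h_j)$ form a basis of $W$. Then choose $g_1,\dots,g_d\in H$ such that the matrix $(F(g_ih_j))$ has nonzero determinant $\theta$. The matrices $E(h)=(F(g_ihh_j))$ satisfy $E(h)=E(1)\pi(h)$. Therefore
$$\theta\chi(h)=\operatorname{tr}\bigl(\operatorname{adj}(E(1))\,E(h)\bigr)\in R_0\qquad(h\in H).$$
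Since $H$ meets every class, $\theta\chi(g)\in R_0$ for all $g\in G(D)$.

The representation $\pi$ is nontrivial and $G$ is simple, so $\pi$ is nontrivial on a root $\mathrm{SL}_2$. The value of $\chi$ on the element $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ of this $\mathrm{SL}_2$ is therefore a polynomial in $\mathbb Z[t]$ of some degree $e\ge1$. Its $(e-1)$-fold finite difference is $mt+m'$ with $m\ne0$.

Thus $\theta(mt+m')\in R_0$ for all $t\in D$. Subtracting the value at $t=0$ gives $cD\subseteq R_0\subseteq B$, where $c=\theta m\ne0$.

*Step 4: all root subgroups.* By Step 1 and (5), there is a basis $a_1,\dots,a_4,a_5=x$ of $\mathfrak u_x$ such that $\exp(cDa_i)\subseteq H$ for every $i$. The map $(t_i)\mapsto\prod\exp(t_ia_i)$ is a $k$-isomorphism of varieties onto $U_x$.

In these coordinates, any $k$-homomorphism $\varphi:\mathbb G_a\to U_x$ is given by polynomials without constant term. Clearing denominators gives $\varphi(\mathfrak b)\subseteq H$ for some nonzero ideal $\mathfrak b$ of $D$. The same holds for $U_{hx}$ whenever $h\in H$.

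Choose $h\in H$ with $(x,hx)\ne0$. Then $P_x$ and $P_{hx}$ are opposite. After conjugating in $G(k)$, we may assume that they are the standard opposite parabolic subgroups whose common Levi subgroup has roots $\pm\alpha$. So there is a nonzero ideal $\mathfrak b$ with $x_\delta(\mathfrak b)\subseteq H$ for all $\delta\ne\pm\alpha$.

For $t,t'\in\mathfrak b$, Chevalley's formula expresses the commutator of $x_{\alpha+\beta}(t)$ and $x_{-\beta}(t')$ as the product of $x_\alpha(\pm tt')$ and elements already known to lie in $H$. Hence $x_\alpha(\mathfrak b^2)\subseteq H$, and similarly for $-\alpha$. Take $\mathfrak a=\mathfrak b^2$. ∎

*Proof of Theorem D(2).* Let $H\le G(\mathcal O_S)$ meet every class. Reduction modulo the powers of a nonzero prime ideal shows, as in Theorem B(2), that $H$ is Zariski dense. Conjugation in $G(k)$ preserves the commensurability class of $G(\mathcal O_S)$. So Proposition 6.1 and (T) show that $H$ has finite index. Apply (J). ∎

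*Proof of Theorem D(1).* Suppose that $k$ has an extension of degree $2$ or $3$. Then $G$ has an anisotropic maximal $k$-torus $T$. For a cubic extension, take its norm-one torus in $\mathrm{SL}_3\le G$. For a quadratic extension, take the product of its norm-one tori in two commuting root subgroups $\mathrm{SL}_2$.

Choose a regular element $\gamma\in T(k)$. A proper parabolic $k$-subgroup containing $\gamma$ would contain $T$. It would then give a nontrivial $k$-character of $T$, which is impossible. So $\gamma$ lies in no proper parabolic $k$-subgroup.

Let $H\le G(k)$ meet every class, and let $M$ be its Zariski closure. By the Borel–Tits theorem [BT], the normalizer of a nontrivial unipotent $k$-subgroup lies in a proper parabolic $k$-subgroup. Since $H$ contains a conjugate of $\gamma$, the group $M^\circ$ is reductive.

The group $M^\circ$ has maximal rank, since $h_\alpha(2)h_\beta(3)$ generates a dense subgroup of a maximal torus. Every proper connected reductive subgroup of maximal rank in $G$ has nontrivial centre, because its roots span a proper sublattice of the root lattice. But $M^\circ$ contains a regular unipotent element, whose centralizer is unipotent. Hence $M=G$.

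By Proposition 6.1 with $D=k$, a conjugate of $H$ contains every root subgroup. Therefore $H=G(k)$.

Conversely, suppose that $k$ has no extension of degree $2$ or $3$. The Galois group acts on the characters of a maximal $k$-torus through a subgroup of the dihedral group of order $12$. A nontrivial such group has a subgroup of index $2$ or $3$. So all maximal $k$-tori of $G$ are split.

Let $g\in G(k)$ have Jordan decomposition $g_sg_u$. The reductive group $C_G(g_s)^\circ$ is split, and $g_s$ is central in it. By [BT], $g_u$ lies in one of its Borel $k$-subgroups. This split solvable group contains $g$ and lies in a Borel $k$-subgroup of $G$. All Borel $k$-subgroups of $G$ are conjugate under $G(k)$, so the group of $k$-points of any one of them meets every conjugacy class. Thus $G(k)$ is not IG. ∎
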